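\documentclass[11pt]{amsart}
\usepackage{amssymb,bm}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\kk}{\bm k}
\newcommand{\oo}{\mathfrak o}
\newcommand{\co}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fM}{\mathfrak M}
\newcommand{\bw}{\mathbf w}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\pr}{\mathrm{pr}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{bigtheorem}{Theorem}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}
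\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Modularity of special cycles in higher signature]{Modularity of special cycles on unitary Shimura varieties of signatures $(2,2)$, $(2,3)$, and $(3,3)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the unitary Shimura varieties over $\Q(\sqrt{-1})$ and $\Q(\sqrt{-3})$ attached to hermitian spaces of signature $(2,2)$ or $(2,3)$, or to the split space of signature $(3,3)$. At every level, we prove that the special cycles span a finite-dimensional subspace of the Chow group, and that their generating series is a holomorphic modular form. There are no Borcherds products for these cycles. The rational equivalences come instead from the Gromov--Witten theory of a Quot scheme on an elliptic curve.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
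\tableofcontents

\section{Introduction}

Let $\kk\subset\C$ be an imaginary quadratic field, let $V$ be a hermitian space over $\kk$ of signature $(p,r)$, and write $Q(x)=\langle x,x\rangle$. The positive definite complex $p$-planes $z\subset V_\R$ form a hermitian symmetric domain $\cD$. It carries a vector bundle $W$ of rank $r$, with fibers $V_\R/z$. Each neat congruence subgroup $\Delta\subset\SU(V)$ determines a smooth quasi-projective complex variety
\[
X_\Delta=\Delta\backslash\cD
\]
of dimension $pr$, to which $W$ descends.

The largest of Kudla's special cycles on $X_\Delta$ have codimension $r$. Their classes in the Chow group are expected to be the coefficients of a modular form \cite{Ku04,Mad}. When $r=1$ the required relations are divisors of rational functions on $X_\Delta$. When $r>1$ they must come from rational functions on subvarieties of codimension $r-1$, and no special cycle has this codimension. This paper produces such relations on several infinite towers with $r=2$ and $r=3$.

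\subsection{The generating series}

A vector $x\in V$ defines a section of $W$, with zero locus $\cD_x=\{z: x\in z\}$. This locus has codimension $r$ if $Q(x)>0$, and is empty if $x\ne0$ and $Q(x)\le0$.

Let $S(V)$ be the space of functions $V\to\C$ that are supported in some lattice and periodic under some lattice. For a $\Delta$-invariant $\varphi\in S(V)$ and a rational $n>0$, set
\[
Z(n,\varphi)=\sum_{\substack{x\in\Delta\backslash V\\ Q(x)=n}}\varphi(x)\,[\Delta_x\backslash\cD_x],
\qquad Z(0,\varphi)=\varphi(0)\,c_r(W).
\]
These classes are compatible with pullback as $\Delta$ shrinks, and we regard them as elements of
\[
\CH^r(X)=\varinjlim_\Delta\CH^r(X_\Delta).
\]
All Chow groups have complex coefficients. For a linear functional $\lambda$ on $\CH^r(X)$, form the series
\[
F_{\lambda,\varphi}=\sum_{n\ge0}\lambda\big(Z(n,\varphi)\big)\,q^n .
\]

\begin{bigtheorem}[Kudla--Millson \cite{KM}]\label{thm:KM}
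Suppose $\varphi$ is $\Delta$-invariant, and the restriction of $\lambda$ to $\CH^r(X_\Delta)$ is the intersection number with a complete subvariety of dimension $r$. Then $F_{\lambda,\varphi}$ is a holomorphic modular form of weight $p+r$ on a congruence subgroup.
\end{bigtheorem}

The problem is to prove this for every $\lambda$. For orthogonal Shimura varieties of signature $(n,2)$ over $\Q$, the corresponding statement is a theorem of Borcherds \cite{Bor}. It was extended to Siegel modular forms of every genus by Zhang \cite{Zh} and Bruinier--Raum \cite{BR}, and then to integral models by Howard--Madapusi \cite{HM}. For unitary groups with $r=1$, see Liu \cite{Liu}, Xia \cite{Xia}, and Raum \cite{Raum}.

All of these arguments start from divisors. Howard and Madapusi identify the absence of Borcherds products as the obstacle to going further. Kudla \cite{Ku21} treats orthogonal Shimura varieties without special divisors, but assumes the Bloch--Beilinson conjecture. The survey \cite{GT} describes the open problems in this direction.

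\subsection{Modularity in the Chow group}

Call $V$ \emph{split} if it is a sum of hyperbolic planes. Our main result is proved in \S\ref{ss:main}.

\begin{bigtheorem}\label{thm:main}
Let $\kk$ be $\Q(\sqrt{-1})$ or $\Q(\sqrt{-3})$. Suppose that $V$ has signature $(2,2)$ or $(2,3)$, or is split of signature $(3,3)$. Let $\varphi\in S(V)$ be arbitrary.
\begin{enumerate}
\item The classes $Z(n,\varphi)$ with $n\ge0$ span a finite-dimensional subspace of $\CH^r(X)$.
\item For every linear functional $\lambda$ on $\CH^r(X)$, the series $F_{\lambda,\varphi}$ converges to a holomorphic modular form of weight $p+r$ on a congruence subgroup.
\end{enumerate}
\end{bigtheorem}

The varieties have dimensions $4$, $6$, and $9$, and the cycles have codimensions $2$, $3$, and $3$. We know of no earlier unconditional result of this kind that covers all levels of a Shimura variety with $p,r\ge2$.

The theorem falls short of the general conjecture in several ways. The fields and signatures are restricted because we use the dominance of a Prym map. We treat only generating series of genus one, and only over $\C$. Finally, we prove that each $F_{\lambda,\varphi}$ is modular, but we do not prove that these forms transform under $\SL_2(\Z)$ by the Weil representation.

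The geometric input has no restriction on dimension. Let $E$ be the elliptic curve with complex multiplication by the integers of $\kk$. Let $\Gamma$ be the group generated by an automorphism of $E$ of order $3$ or $4$ and the translations by $E[N]$. On the moduli stack of $\Gamma$-covers of pointed stable curves of genus $g$, the covers with an equivariant map to $E$ of degree $n|\Gamma|$ define a virtual cycle $\cZ_n$ of codimension $g-1$. The following is stated precisely as Theorem \ref{thm:algebraic}.

\begin{bigtheorem}\label{thm:intro algebraic}
Fix $N$, the genus $g\ge2$, and the number of marked points. Pull back $\sum\cZ_nq^n$ to a family of covers whose Prym varieties do not degenerate and whose components carry enough marked points, and apply a linear functional on the Chow group. The series obtained in this way span a finite-dimensional space, and any three of them satisfy a nontrivial homogeneous polynomial equation.
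\end{bigtheorem}

Schoen \cite{Sch} and Koike \cite{Koi} used the same Prym varieties to study Weil classes. The link between maps to elliptic curves and special cycles appears in the work of Greer--Lian \cite{GL}; see also \cite{GGI}. In cohomology, Oberdieck--Pixton \cite{OP} proved that the Gromov--Witten classes of an elliptic curve are quasimodular.

\subsection{Outline of the paper}

In \S\ref{s:prym} we take $V$ split of signature $(r,r)$, with $r=2$ or $3$. We dominate $X_\Delta$ by a family of covers of stable curves of genus $r+1$, on which the special cycles become the cycles $\cZ_n$. The translations in $\Gamma$ record the level of $\varphi$.

In \S\ref{s:quot} we introduce a Quot scheme $Y$ with commuting actions of $\Gamma$ and $\mathbb G_m$. Its anticanonical bundle is nef, so its equivariant Gromov--Witten classes are polynomials in the variable $u$ that records the anticanonical degree. We expand these classes by virtual localization \cite{GP}, organized as in Givental \cite{Giv}. Obtaining relations from localization on spaces of rank two sheaves is an established idea; see \cite{Moc,MOP}.

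One fixed component of $Y$ is a projective bundle over $E$. In \S\ref{s:algebraic} we isolate its contribution by inserting an idempotent of the quantum cohomology of $Y$ at many marked points. What survives in codimension $g-1$ is a multiple of $\sum\cZ_nq^n$, evaluated at a value of $q$ that depends nontrivially on $u$. The idempotent is an algebraic function of $u$, and Theorem \ref{thm:intro algebraic} follows.

By Theorem \ref{thm:KM}, some of the series $F_{\lambda,\varphi}$ are modular. Hence all of them are algebraic over the ring of modular forms. In \S\ref{s:modular} we pass from algebraicity to modularity, as Bruinier and Raum do in a different setting. Hecke operators exclude singularities, and an argument of Serre and Berger \cite{Ber} excludes noncongruence subgroups. The remaining spaces $V$ are handled by the embedding trick of \cite{YZZ,Ku21,HM}.

\section{Special cycles and covers of curves}\label{s:prym}

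From now on $\kk$ is $\Q(\sqrt{-3})$ or $\Q(\sqrt{-1})$, and $m$ is $3$ or $4$, respectively. Let $\oo\subset\kk$ be the ring of integers, $\mu\subset\oo^\times$ the group of $m$-th roots of unity, and $E=\C/\oo$.

\subsection{Basic properties of special cycles}

A unitary similitude $\sigma$ of $V$ with multiplier $\nu>0$ acts on $\CH^r(X)$, and
\begin{equation}\label{similitude}
\sigma_*Z(n,\varphi\circ\sigma)=Z(\nu n,\varphi).
\end{equation}
Scalars act trivially on $\CH^r(X)$.

Suppose $\varphi$ is the characteristic function of a $\Delta$-stable coset $b+L$ of a lattice. The quotient
\[
Z(n,b+L)=\Delta\Big\backslash\bigsqcup_{\substack{x\in b+L\\ Q(x)=n}}\cD_x
\]
is finite and unramified over $X_\Delta$. If $\pi:B\to X_\Delta$ is a morphism from a smooth variety, then $\pi^*Z(n,\varphi)$ is the codimension $r$ part of the pushforward of
\begin{equation}\label{segre}
c(\pi^*W)\cap s\big(Z(n,b+L)\times_{X_\Delta}B,\;B\big).
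\end{equation}
Here $s$ denotes the Segre class of the normal cone. This is \cite[Proposition 6.1]{Ful}, in its version for unramified morphisms, and it also holds for $n=0$.

Let $V'$ be a second hermitian space, which may be positive definite. The zero locus of $(x,x')$ on $\cD\times\cD'$ is $\cD_x\times\cD'_{x'}$. Thus \eqref{segre} shows that the special cycles for $V\oplus V'$ restrict as
\begin{equation}\label{product}
Z(n,\varphi\otimes\varphi')|_{X\times X'}=\sum_{n_1+n_2=n}Z(n_1,\varphi)\times Z(n_2,\varphi').
\end{equation}

\subsection{Virtual cycles on moduli of covers}

Fix $N\ge1$, and let $\Gamma=E[N]\rtimes\mu$ act on $E$ by affine maps. We write $\cK_{g,s}(\mathcal X)$ for the stack of balanced twisted stable maps to $\mathcal X$ of genus $g$ with $s$ marked points \cite{AGV}. Marked points have trivial stabilizers unless we say otherwise. The stack
\[
\fB=\cK_{g,s}(B\Gamma)
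\]
is smooth and proper \cite{ACV}. It parametrizes $\Gamma$-torsors $\widetilde C\to C$ over twisted stable curves.

Through the quotient $\Gamma\to\mu$, such a torsor determines a rank one local system $\Lambda$ of $\oo$-modules on $C$, and a line bundle $\eta=\Lambda\otimes_\oo\co_C$. The torsor itself amounts to the $\mu$-torsor together with a torsor under $N^{-1}\Lambda/\Lambda$.

As $E$ contains no rational curves, the morphism $\cK_{g,s}([E/\Gamma])\to\fB$ involves no stabilization. Its fiber is the space of $\Gamma$-equivariant maps $x:\widetilde C\to E$, and its relative obstruction theory is $R\Gamma(C,\eta)$, of Euler characteristic $1-g$. Let $\fM_n$ be the part on which $\deg(x)=n|\Gamma|$, and let
\[
\cZ_n\in\CH^{g-1}(\fB)
\]
be the pushforward of $[\fM_n]^\vir$.

\begin{definition}\label{def:good}
Suppose $g\ge2$. A point of $\fB$ is \emph{good} if the following hold.
\begin{enumerate}
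\item We have $H^0(C,\eta)=0$, and pullback to the normalization gives an isomorphism $H^1(C,\eta)\to H^1(C^\nu,\eta)$.
\item In the stable curve obtained by forgetting all marked points, every irreducible component contains at least $g$ distinct smooth points that are images of marked points.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:algebraic}
Fix $N$, $g\ge2$, and $s$. Let $\mathcal A$ be the span of all series
\[
\sum_n\lambda(f^*\cZ_n)\,q^n,
\]
where $f:B\to\fB$ is a morphism from a smooth variety whose image consists of good points, and $\lambda$ is a linear functional on $\CH^{g-1}(B)$. Then $\mathcal A$ is finite-dimensional, and any three of its elements satisfy a nontrivial homogeneous polynomial equation over $\C$.
\end{theorem}

The proof occupies \S\ref{s:quot} and \S\ref{s:algebraic}.

\subsection{The Prym map}

Let $C$ be a smooth curve of genus $g=r+1$ with a connected $\mu$-torsor. Give $H^1(C,\Lambda_\Q)$ the hermitian form with
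\begin{equation}\label{degree form}
Q(\xi)=\frac{\sqrt{-1}}{2\,\mathrm{area}(E)}\int_C\xi\wedge\overline\xi .
\end{equation}
In a suitable symplectic basis the monodromy of $\Lambda$ is supported on one handle, and that handle contributes no rational cohomology. Hence $V=H^1(C,\Lambda_\Q)$ is the split space of signature $(r,r)$.

The subspace $H^0(C,\omega_C\otimes\eta)\subset V_\R$ is a point of $\cD$, at which the fiber of $W$ is $H^1(C,\eta)$. Varying the complex structure of $C$ defines the \emph{Prym map}.

\begin{lemma}\label{lem:dominant}
If $r\in\{2,3\}$, the image of the Prym map contains a nonempty open subset of $\cD$.
\end{lemma}

\begin{proof}
For $r=3$ the source and target have dimension $9$. The Prym map is generically finite by Faber \cite{Fab} when $m=3$, and by Koike \cite[Theorem 2.1]{Koi} when $m=4$.

For $r=2$ we show that the codifferential
\[
H^0(\omega_C\otimes\eta)\otimes H^0(\omega_C\otimes\eta^{-1})\to H^0(\omega_C^2)
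\]
is injective for a general $C$ of genus $3$. If the pencil $|\omega_C\otimes\eta|$ has a base point, then $\eta\cong\co(P-P')$ for two distinct points. In that case $C$ is a degree $m$ cover of $\PP^1$ with two totally ramified points and at most six other branch points. Such curves have at most five moduli. So the pencil is base point free for general $C$, and the kernel of the codifferential is $H^0(\eta^{-2})=0$.
\end{proof}

\begin{proposition}\label{prop:prym}
Let $V$ be split of signature $(r,r)$ with $r\in\{2,3\}$, and let $\Phi\subset S(V)$ be finite-dimensional. There are positive integers $N$, $s$, and $c$ such that, with $g=r+1$,
\[
\sum_n\lambda\big(Z(c^2n,\varphi)\big)\,q^n\in\mathcal A
\]
for all $\varphi\in\Phi$ and all functionals $\lambda$ on $\CH^r(X)$.
\end{proposition}

\begin{proof}
Let $L\subset V$ be the image of $H^1(C,\Lambda)$. Choose $c$ and $N$ so that each function $x\mapsto\varphi(cx)$ with $\varphi\in\Phi$ is a combination of the characteristic functions of the cosets $b\in N^{-1}L/L$. By \eqref{similitude} it suffices to treat these characteristic functions, with $c=1$. Choose $\Delta$ fixing every $b$. Lift each $b$ to $H^1(C,N^{-1}\Lambda)$, and let $\overline b\in H^1(C,N^{-1}\Lambda/\Lambda)$ be the image of the lift.

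\emph{Step 1: the family.} Choose a smooth variety $B^\circ$, generically finite and dominant over $\mathcal M_g$, that carries a family of connected $\mu$-torsors with Prym map $\pi:B^\circ\to X_\Delta$. We may assume that it also carries, for each $b$, a family of $\Gamma$-torsors that lifts the $\mu$-torsors and has class $\overline b$.

After an alteration the curves extend to a family of stable curves over a projective model of $B^\circ$. Each fiber is met transversally by some hypersurface section of the total space, in at least $g$ smooth points on each component. This is an open condition on the fiber, so finitely many hypersurface sections serve for all fibers. After a further alteration they split into sections, and we use these as marked points.

By the properness of $\fB$ and one more alteration, we obtain a smooth projective $\overline B$ with morphisms $f_b:\overline B\to\fB$, on which $\pi$ extends to a morphism to the Baily--Borel compactification of $X_\Delta$. Condition (2) of Definition \ref{def:good} holds everywhere on $\overline B$. Let $B=\pi^{-1}(X_\Delta)$. By Lemma \ref{lem:dominant}, the projective morphism $\pi:B\to X_\Delta$ is surjective. Hence $\pi^*$ is injective on Chow groups.

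\emph{Step 2: the singular fibers.} Let $C_0$ be the twisted curve at a point of $B$, and $C_t$ a nearby smooth fiber. The local system $H^1(C_t,\Lambda_\Q)$ is pulled back from $X_\Delta$, so it has trivial local monodromy. Apply the Picard--Lefschetz formula to the $\mu$-covers. Its coefficients all have the same sign, so every class in $H^1(C_t,\Lambda_\Q)$ vanishes on every vanishing cycle.

This has two consequences. First, $H^1(C_0,\Lambda_\Q)$ has no part of weight zero, which gives condition (1) of Definition \ref{def:good}. Second, the specialization map $H^1(C_0,\Lambda)\to H^1(C_t,\Lambda)$ is a rational isomorphism. By the Leray sequence for $C_t\to C_0$, specialization on $H^1$ is injective for any local system. For $\Lambda$ its cokernel embeds in the sum of the stalks at the nodes, and so is torsion free. Therefore the groups $H^1(C,\Lambda)$ form a local system on all of $B$.

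The bundle with fibers $H^1(C,\eta)$ is $\pi^*W$, because the two are quotients of the same flat bundle and agree on a dense open subset.

\emph{Step 3: the cycles.} An equivariant map $\widetilde C\to E$ is a section of the $\eta/\Lambda$-torsor induced from the torsor $\overline b$. Equivalently, it is a section of $\eta/N^{-1}\Lambda$ together with an isomorphism between $\overline b$ and the torsor of lifts of this section to $\eta/\Lambda$.

As $H^0(C,\eta)=0$, sections of $\eta/N^{-1}\Lambda$ correspond to classes $\xi\in H^1(C,N^{-1}\Lambda)$ with trivial image in $H^1(C,\eta)$. The isomorphism exists exactly when $\xi$ reduces to $\overline b$, and then there are $|H^0(C,N^{-1}\Lambda/\Lambda)|$ choices for it. The classes reducing to $\overline b$ map onto $b+L$ with finite fibers of constant size. By \eqref{degree form}, the resulting map to $E$ has degree $Q(\xi)|\Gamma|$.

By Step 2 this description holds in analytic families over $B$. It identifies $\fM_n\times_{\fB,f_b}B$ with a finite \'etale cover of $Z(n,b+L)\times_{X_\Delta}B$, whose degree $e_b>0$ is independent of $n$. The obstruction bundle is $\pi^*W$, so the virtual class is given by the formula \eqref{segre}. Thus
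\[
f_b^*\cZ_n=e_b\,\pi^*Z(n,1_{b+L}).
\]
The proposition follows from the injectivity of $\pi^*$.
\end{proof}

\section{A Quot scheme with nef anticanonical bundle}\label{s:quot}

Keep the group $\Gamma$ of \S\ref{s:prym}. In this section we construct the target variety and record the form of the localization formula that we need.

\subsection{The Quot scheme}

Fix a $\Gamma$-equivariant line bundle $\mathcal L$ on $E$ of degree $d\ge5$, for example a large power of $\co(E[N])$. Let $Y$ parametrize the exact sequences
\[
0\to\mathcal S\to\co_E^{\oplus2}\to\mathcal Q\to0
\]
with $\mathcal Q$ of length $d$ and $\det\mathcal S\cong\mathcal L^{-1}$. The full Quot scheme is smooth, and its determinant map to $\mathrm{Pic}^{-d}(E)$ is equivariant for translations. Hence $Y$ is smooth and projective.

The group $\Gamma$ acts on $Y$, as does the torus $T=\mathbb G_m$ scaling the first copy of $\co_E$. The two actions commute. The $T$-fixed components $Y_0,\dots,Y_d$ are
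\[
Y_a=\{\co(-D_1)\oplus\co(-D_2):\ \deg D_1=a,\ D_1+D_2\in|\mathcal L|\},
\]
and their normal bundles $\mathcal N_a$ have weights $\pm1$. The components $Y_0$ and $Y_d$ are projective spaces. Each of the others is a fiber product of projective bundles over $\mathrm{Pic}^a(E)$.

The group $\mu$ has no invariants in $H^1(E,\Q)$ or in $\mathrm{Pic}^0(E)_\Q$. Therefore
\[
H_a:=\CH^*(Y_a)^\Gamma=H^*(Y_a,\C)^\Gamma
\]
is the even cohomology of $Y_a$.

We will mainly use $Y_1=\PP(\mathcal V)\to E$. Here $\mathcal V$ has fibers $H^0(E,\mathcal L(-x))$, so it has rank $\rho=d-1$ and degree $-d$. Put $\zeta=c_1(\co(1))$ and $\delta=c_1(\mathcal V)$. The classes $\zeta^i$ and $\delta\zeta^i$ with $0\le i<\rho$ form a basis of $H_1$.

Let $\beta_1$ be the class of a line in a fiber of $Y_1\to E$. Let $\beta_0$ be the rational curve class on $Y_1$ that has degree one over $E$ and satisfies $c_1(T_{Y_1/E})\cdot\beta_0=0$. Finally, let $h$ be the pullback of the hyperplane class under the support map $Y\to|\mathcal L|$.

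\begin{lemma}\label{lem:nef}
The class $c_1(Y)$ is nef and $A=c_1(Y)+h$ is ample. Moreover,
\[
A\cdot\beta_1=3,\qquad A\cdot\beta_0>0,\qquad c_1(Y)\cdot\beta_0>0 .
\]
\end{lemma}

\begin{proof}
Let $\pi:E\times Y\to Y$ be the projection. Up to a trivial bundle, $T_Y$ has the class of $\pi_*\mathcal Hom(\mathcal S,\mathcal Q)$. We have $c_1(\mathcal Q)=c_1(\mathcal L)+h$. So for a line bundle $\mathcal M$ on $E$, Grothendieck--Riemann--Roch gives
\[
c_1(Y)=2c_1(\pi_*\mathcal Q)+2dh,\qquad
c_1\big(\pi_*(\mathcal Q\otimes\mathcal M)\big)=c_1(\pi_*\mathcal Q)+\deg(\mathcal M)\,h .
\]

Take $\mathcal M\not\cong\mathcal L$ of degree $d$. Each $\mathcal S$ contains $(\mathcal L^{-1})^{\oplus2}$ with torsion quotient, so $H^1(E,\mathcal S\otimes\mathcal M)=0$. Hence $\pi_*(\mathcal Q\otimes\mathcal M)$ is globally generated. Twice its first Chern class is $c_1(Y)$, which is therefore nef. By Grothendieck's embedding of the Quot scheme, $c_1(Y)+jh$ is ample for large $j$. Together with nefness, this shows that $A$ is ample.

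On $Y_1$, the bundle $\pi_*(\mathcal Q\otimes\mathcal M)$ is the sum of the globally generated bundles with fibers $\mathcal M_x$ and $H^0(\mathcal M|_{D_2})$. On a fiber of $Y_1\to E$, the first is trivial and the second is the quotient of a trivial bundle by $\co(-1)$. So $c_1(Y)\cdot\beta_1=2$, while $h\cdot\beta_1=1$.

Let $P\in E$ act on $Y_1$ by translating $x$ by $\rho P$ and $D_2$ by $-P$. The bundle $T_{Y_1/E}$ is trivial along the orbit maps, so $\beta_0$ is a positive multiple of the class of an orbit. Thus $A\cdot\beta_0>0$. The summand with fibers $\mathcal M_x$ shows that $c_1(Y)\cdot\beta_0\ge2d$.
\end{proof}

\subsection{Gromov--Witten classes}

We set the equivariant parameter of $T$ equal to $1$. Let $H$ be the resulting specialization of $\CH_T^*(Y)^\Gamma$. Restriction identifies $H$ with $\bigoplus_aH_a$, and the equivariant Poincar\'e pairing $(\cdot,\cdot)$ on $H$ is nondegenerate.

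Record the class $\beta$ of a curve in $[Y/\Gamma]$ by the monomial
\[
\bw^\beta=u^{c_1(Y)\cdot\beta}\,w^{A\cdot\beta}.
\]
Let $\K$ be an algebraic closure of $\C(u)((w))$, with its $w$-adic valuation. It contains the field
\[
\K_0=\C((w))(u),
\]
which has transcendence degree one over $\C((w))$.

For $\gamma_1,\dots,\gamma_s\in H$ define
\[
\Omega_{g,s}(\gamma_1,\dots,\gamma_s)=\sum_\beta\bw^\beta\,
\mathrm{st}_*\Big(\prod_j\mathrm{ev}_j^*\gamma_j\cap[\cK_{g,s}([Y/\Gamma],\beta)]^\vir\Big),
\]
where $\mathrm{st}$ is the stabilization morphism to $\fB$. This is a series with coefficients in $\CH^*(\fB)$.

\begin{lemma}\label{lem:polynomial}
For every functional $\lambda$ on $\CH^*(\fB)$, the series $\lambda\,\Omega_{g,s}(\gamma_1,\dots,\gamma_s)$ lies in $\C[[w]][u]$. Its degree in $u$ is bounded in terms of $g$, $s$, and $Y$.
\end{lemma}

\begin{proof}
The exponents of $u$ are nonnegative because $c_1(Y)$ is nef. We may assume that the $\gamma_j$ belong to a fixed basis consisting of images of homogeneous equivariant classes. The $\beta$-term is then the specialization of a class in $\CH_T^*(\fB)$ of degree
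\[
\sum_j\deg\gamma_j+(g-1)\dim Y-c_1(Y)\cdot\beta .
\]
It vanishes when this number is negative.
\end{proof}

Taking $g=0$ and $s=3$ gives the equivariant quantum product $\star$ of $Y$, restricted to $\Gamma$-invariant classes. It makes $H\otimes\K$ a commutative algebra with unit. By Lemma \ref{lem:polynomial} this algebra is defined over $\K_0$. In particular, \emph{the coordinates of its idempotents are algebraic over $\K_0$}.

\subsection{Localization}

On a stack of stable maps, $\psi$ denotes the cotangent class at a marked point. We write $\overline\psi$ for the cotangent class pulled back from the stack of stable covers to which we are pushing forward. The universal curve and the universal map are denoted by $\pi$ and $\mathrm{ev}$.

\begin{proposition}\label{prop:graph}
There are series $\mathsf T_a(\psi)\in wH_a[u][[w,\psi]]$ and linear maps $R_{a,i}:H\to H_a[u][[w]]$, independent of $g$ and $s$, with
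\[
R_{a,0}(\gamma)\equiv\gamma|_{Y_a}\pmod w
\]
and with the following property.

The class $\Omega_{g,s}(\gamma_1,\dots,\gamma_s)$ is a sum of terms indexed by the stable graphs of genus $g$ with $s$ legs whose vertices $v$ carry labels $a(v)\in\{0,\dots,d\}$. To form a term, take the virtual class of
\[
\prod_v\cK_{g_v,\,s_v+s_v'}\big([Y_{a(v)}/\Gamma],\beta_v\big),
\]
where $s_v$ is the valence of $v$, and cap it with
\begin{enumerate}
\item the class $e_T(R\pi_*\mathrm{ev}^*\mathcal N_{a(v)})^{-1}$ at each vertex;
\item the class $\mathsf T_{a(v)}(\psi)$ at each of the $s_v'$ additional marked points;
\item the class $\sum_iR_{a(v),i}(\gamma_j)\,\overline\psi{}^{\,i}$ at the leg $j$;
\item for each edge, a series in the two classes $\psi$ at its ends, with coefficients pulled back by the two evaluation maps.
\end{enumerate}
Then push forward to $\prod_v\fB_v$, where $\fB_v=\cK_{g_v,s_v}(B\Gamma)$, and on to $\fB$ by gluing. Finally, sum with the weights $\prod_v\bw^{\beta_v}/s_v'!$.
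\end{proposition}

The marked points at the ends of edges may be twisted. The products over $v$ are fiber products over the inertia stack of $B\Gamma$, and are \'etale over the ordinary products. Numerical factors for graphs with edges are absorbed into (4), whose exact form will not matter.

\begin{proof}
We apply the virtual localization theorem \cite{GP}. The fixed loci for a $\mathbb G_m$-action with nonisolated fixed points are described in \cite{MM,FL}, and the modifications for twisted curves are in \cite{CLiu}.

In a $T$-fixed stable map, each component that survives in the stabilization maps to the fixed locus. Consider the maximal connected subcurves that map to the fixed locus and contain such a component. These are the vertices of the graph. The rest of the curve consists of rational trees of three kinds: those with one attaching node and no marked point, those with one attaching node and one marked point, and those with two attaching nodes and no marked point. Trees of the first two kinds have no twisted points.

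The virtual class and the virtual normal bundle split along the attaching nodes. At such a node, $T$ acts with a nonzero weight on the branch belonging to the tree. So the factor that smooths the node expands as a power series in the class $\psi$ of the vertex. Push forward along the evaluation maps of the moduli of trees. Trees of the first kind give $\mathsf T_a(\psi)$, and trees of the third kind give (4). A leg carries the sum of $\gamma_j|_{Y_a}$ and the contribution of trees of the second kind, which is a series in $\psi$ divisible by $w$.

It remains to replace $\psi$ by $\overline\psi$ at the legs, as in \cite{KoM}. The difference $\psi-\overline\psi$ at a leg is the virtual divisor on which that marked point lies on a contracted tree. Split the virtual class along this divisor and integrate over the genus zero factor. For $\gamma\in H_a$, this replaces the insertion $\gamma\psi^{i+1}$ by
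\[
\gamma\psi^i\overline\psi+\gamma',
\]
where $\gamma'\in wH_a[u][[w]]$ depends only on $\gamma$ and $i$. It is divisible by $w$ because the genus zero factor must have nonzero degree or an additional marked point. Iterating gives (3).
\end{proof}

Write $R_a=R_{a,0}$. The map $(R_a)_a:H\otimes\K\to\bigoplus_aH_a\otimes\K$ is an isomorphism, since it is one modulo $w$. Let $I_a$ be the preimage of the $a$-th summand.

For $g=0$ and $s=3$ the only stable graph has one vertex, and $\overline\psi=0$. Proposition \ref{prop:graph} becomes
\begin{equation}\label{three point}
(\gamma_1\star\gamma_2,\gamma_3)=\sum_a\langle R_a\gamma_1,R_a\gamma_2,R_a\gamma_3\rangle_a ,
\end{equation}
where $\langle\cdot,\cdot,\cdot\rangle_a$ is the genus zero invariant of $Y_a$ formed with the factors (1) and (2).

\begin{lemma}\label{lem:ideals}
Each $I_a$ is an ideal of $(H\otimes\K,\star)$, generated by an idempotent $1_a$.
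\end{lemma}

\begin{proof}
By \eqref{three point} we have $I_a\star I_{a'}=0$ for $a\ne a'$. Write $1=\sum1_a$ with $1_a\in I_a$. Then multiplication by $1_a$ is the projection onto $I_a$.
\end{proof}

\section{Algebraicity of the generating series}\label{s:algebraic}

We now prove Theorem \ref{thm:algebraic}. The contribution of $Y_1$ is an integral over maps to $E$ of an integral over their lifts to $\PP(\mathcal V)$. We begin with the inner integral.

\subsection{Sections of projective bundles}

By the projective bundle formula, the class of $\mathcal N_1$ in equivariant $K$-theory is a sum of terms $\pm\mathcal W_i\otimes\co(j_i)$. Each $\mathcal W_i$ is a $\Gamma$-equivariant bundle on $E$ of $T$-weight $\pm1$. Define $n_0>0$ by
\[
\Z n_0=\{n\in\Q:\ n\deg\mathcal V\in\Z\text{ and } n\deg\mathcal W_i\in\Z\text{ for all }i\}.
\]

Fix $n\in\Z n_0$. Consider a point of $\fB$, together with bundles $\mathcal V'$ and $\mathcal W_i'$ on $C$ that have the same ranks as $\mathcal V$ and $\mathcal W_i$, and $n$ times their degrees. A point of $\fM_n$ gives such data by pullback along $C\to[E/\Gamma]$. Bundles on $C$ have integral degree, so $\fM_n$ is empty unless $n\in\Z n_0$.

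On $\PP(\mathcal V')$ we define $\zeta$, $\delta$, and $\mathcal N_1$ by the same formulas as on $Y_1$. We use the basis of $H_1$ to transport $\mathsf T_1(\psi)$, $c_1(Y)$, and $A$. The class of a section is determined by its degrees against $\zeta$ and $\delta$, so it can be written as
\[
\beta=n\beta_0+j\beta_1,\qquad j\in\Q .
\]
Let $\mathfrak P_{\beta,s'}$ be the stack of stable maps $C'\to\PP(\mathcal V')$ of class $\beta$, with $s+s'$ marked points, for which $C'\to C$ is the stabilization forgetting the last $s'$ points. The obstruction theory $R\pi_*\mathrm{ev}^*T_{\PP(\mathcal V')/C}$ gives it a virtual class of dimension
\begin{equation}\label{vdim}
\rho j+(\rho-1)(1-g)+s'.
\end{equation}

Put $\overline H=(H_1/\delta H_1)\otimes\K=H^*(\PP^{\rho-1},\K)$. For $v_1,\dots,v_s\in\overline H$ define
\[
J_{g,n}(v_1,\dots,v_s)=\sum_{\beta,s'}\frac{\bw^\beta}{s'!}\int_{[\mathfrak P_{\beta,s'}]^\vir}
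\frac{\prod_{i\le s}\mathrm{ev}_i^*v_i\ \prod_{i>s}\mathsf T_1(\psi_i)}{e_T(R\pi_*\mathrm{ev}^*\mathcal N_1)} .
\]

These integrals are invariant under deformation of the cover and the bundles. Every such datum deforms to one on a smooth curve, where the torsor plays no role. Bundles of given rank and degree on smooth curves form a connected family. So $J_{g,n}$ depends only on $g$, $n$, and the $v_i$.

We may therefore compute $J_{g,n}$ on an untwisted nodal curve, with $n$ distributed over the components in any way. The splitting property of virtual classes \cite{Beh} shows that these invariants glue at the nodes through the pairing
\[
(v,v')=\int_{\PP^{\rho-1}}\frac{vv'}{e_T(\mathcal N_1)} .
\]
In particular, $(v_1\cdot v_2,v_3)=J_{0,0}(v_1,v_2,v_3)$ defines a commutative and associative product on $\overline H$.

\begin{proposition}\label{prop:seidel}
The algebra $\overline H$ is isomorphic to $\K^\rho$. If $\varepsilon$ is a primitive idempotent, there is an $\alpha\in\K$ such that
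\[
J_{g,n}(\varepsilon,\dots,\varepsilon)=(\varepsilon,\varepsilon)^{1-g}\,\alpha^{n/n_0}.
\]
The leading term of $\alpha$ is $\bw^{n_0\beta_0}$ times a nonzero complex number.
\end{proposition}

\begin{proof}
Let $y$ be a $\rho$-th root of $\bw^{\beta_1}$. By Lemma \ref{lem:nef} it has valuation $3/\rho<1$. Consider a term of $J_{g,n}(\zeta^{i_1},\dots,\zeta^{i_s})$ in which the Euler class and the classes $\mathsf T_1$ contribute total degree $D\ge0$. By \eqref{vdim} it vanishes unless
\[
\bw^\beta=\bw^{n\beta_0}\,y^{\,i_1+\dots+i_s+(\rho-1)(g-1)}\,y^{D-s'} .
\]
Each of the $s'$ factors $\mathsf T_1$ is divisible by $w$. Hence the sum converges, and
\begin{equation}\label{normalized}
\bw^{-n\beta_0}\,y^{(\rho-1)(1-g)}\,J_{g,n}\big((\zeta/y)^{i_1},\dots,(\zeta/y)^{i_s}\big)
\end{equation}
has nonnegative valuation. Its residue comes from the term with $D=s'=0$, and so is a complex number.

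Give $\overline H$ the integral structure with basis $(\zeta/y)^i$. The pairing $y^{\rho-1}(\cdot,\cdot)$ is integral, and reduces to the Poincar\'e pairing up to sign. When $D=0$ the Euler class is a sign, determined by the Euler characteristic of the weight $-1$ part of $\mathcal N_1$. Thus the product is integral, and it reduces to the quantum cohomology ring of $\PP^{\rho-1}$ with quantum parameter $\pm1$. That ring is semisimple. By Hensel's lemma $\overline H\cong\K^\rho$, and the primitive idempotents form an integral basis whose reduction is defined over $\C$.

The next step is the usual construction of Seidel elements \cite{Sei}. Degenerating a four-pointed rational curve shows that there are $A_n\in\overline H$ with
\[
J_{0,n}(v_1,v_2,v_3)=(A_n\cdot v_1\cdot v_2,v_3),\qquad A_{n+n'}=A_n\cdot A_{n'},\qquad A_0=1 .
\]
By \eqref{normalized}, each $\bw^{-n\beta_0}A_n$ is integral with reduction defined over $\C$. Apply this to $n=\pm n_0$. It follows that the eigenvalue $\alpha$ of $A_{n_0}$ on $\varepsilon$ has the stated leading term. The formula for $J_{g,n}$ follows by degenerating to a curve all of whose components are rational with three special points.
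\end{proof}

Fix such an $\varepsilon$ and $\alpha$.

\begin{lemma}\label{lem:idempotent}
There is an idempotent $e\in I_1$ such that the image of $R_1e$ in $\overline H$ is a nonzero multiple of $\varepsilon$.
\end{lemma}

\begin{proof}
Let $\overline R:I_1\to\overline H$ be the surjection induced by $R_1$. A genus zero stable map to $Y_1$ lies in a fiber over $E$. Therefore $\langle v_1,v_2,\delta v_3\rangle_1$ is a fixed nonzero multiple of $J_{0,0}(v_1,v_2,v_3)$.

Apply \eqref{three point} to $\gamma_1,\gamma_2\in I_1$ and to all $\gamma_3\in\ker\overline R$. It shows that $\overline R\gamma_1\cdot\overline R\gamma_2$ depends only on $\gamma_1\star\gamma_2$. Hence
\[
\overline R(\gamma_1\star\gamma_2)\cdot\overline R(1_1)=\overline R\gamma_1\cdot\overline R\gamma_2 .
\]
So $\overline R(1_1)$ is a unit, and $\gamma\mapsto\overline R\gamma/\overline R(1_1)$ is a surjection of finite-dimensional commutative algebras. Take $e$ to be an idempotent lifting $\varepsilon$.
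\end{proof}

\subsection{Isolating one fixed component}

Let $\fB_v$ be a connected component of $\cK_{g_v,s_v}(B\Gamma)$, with twisted marked points allowed. The line bundle $\eta$ has finite order, so $h^0(\eta)$ is $1$ if the $\mu$-torsor is trivial and $0$ otherwise. Hence $h_v=\dim H^1(C,\eta)$ is constant on $\fB_v$.

\begin{lemma}\label{lem:vertex}
Over $\fB_v$, the stabilization morphism from $\cK_{g_v,s_v+s'}([Y_1/\Gamma],\beta)$ factors through a proper morphism $\varpi$ to a stack $\fM_v$ with a virtual class of dimension $\dim\fB_v-h_v$. The virtual class of the source is $\varpi^![\fM_v]^\vir$ for a bivariant class $\varpi^!$.
\end{lemma}

\begin{proof}
First take $\fM_v$ to be the relevant part of $\cK_{g_v,s_v}([E/\Gamma])$. Maps to $E$ are constant on rational curves, and contracting rational trees does not change $R\Gamma(C,\eta)$. So the stack of prestable maps to $[E/\Gamma]$, with its obstruction theory, is the base change of $\fM_v$ along the flat stabilization morphism for prestable covers. The source is open in the stack of lifts of such maps to $[Y_1/\Gamma]$, and has the relative obstruction theory $R\pi_*\mathrm{ev}^*T_{Y_1/E}$.

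Let $\varpi^!$ be the composite of the flat pullback and this virtual pullback. The identity of virtual classes follows from the tangent sequence of $Y_1\to E$ and the functoriality of virtual pullbacks \cite{Man}. This proves the lemma if $h^0(\eta)=0$.

If $h^0(\eta)=1$, translations of $E$ act freely on the maps to $E$ from a given cover. Replace $\fM_v$ by its quotient by these translations. The quotient map is smooth and proper of relative dimension one. The quotient is unramified over $\fB_v$, with obstruction bundle $H^1(C,\eta)$, and its virtual class pulls back to the original one.
\end{proof}

Consequently, for any operational class $\theta$ on the source, the pushforward of $\theta\cap\varpi^![\fM_v]^\vir$ is an operational class on $\fM_v$ applied to $[\fM_v]^\vir$. Operational classes of negative degree vanish. So the image in $\fB_v$ has only components of codimension at least $h_v$. The degree zero part of the operational class is the locally constant function obtained by integrating $\theta$ over the virtual fibers of $\varpi$. The same reasoning applies to a product over several vertices.

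\begin{proposition}\label{prop:key}
Let $f:B\to\fB$ be as in Theorem \ref{thm:algebraic}. The codimension $g-1$ part of $f^*\Omega_{g,s}(e,\dots,e)$ is
\[
\kappa\sum_nf^*\cZ_n\;\alpha^{n/n_0},
\]
where $\kappa\in\K^\times$ does not depend on $B$ or $f$.
\end{proposition}

\begin{proof}
Consider a term of Proposition \ref{prop:graph}, restricted to a connected component of $\prod_v\fB_v$. Suppose it contributes in codimension $g-1$ after pullback to $B$. Then the image of this component contains a good point $C$, glued from curves $C_v$. Condition (1) of Definition \ref{def:good} gives
\begin{equation}\label{sum}
\sum_vh_v=g-1 .
\end{equation}

There are three sources of codimension. Each edge contributes one. Each leg at a vertex with label $a\ne1$ contributes at least one, because $R_ae=0$ makes its insertion divisible by $\overline\psi$. Each vertex with label $1$ contributes at least $h_v$, by Lemma \ref{lem:vertex}. Hence
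\begin{equation}\label{count}
\#\{\text{edges}\}+\#\{\text{legs at vertices with }a(v)\ne1\}+\sum_{a(v)=1}h_v\le g-1 .
\end{equation}

Suppose that some vertex has $a(v)\ne1$ and $h_v>0$. Then $C_v$ contains a component that survives when all marked points are forgotten. Otherwise the $\Gamma$-cover of $C_v$ would be a disjoint union of rational trees, and $h_v$ would vanish. By condition (2) of Definition \ref{def:good}, this component contains $g$ distinct smooth points that are images of marked points. Over each of them $v$ has a leg or an edge, and these are all different. This contradicts \eqref{count}.

So $h_v=0$ whenever $a(v)\ne1$. By \eqref{sum} and \eqref{count}, the graph has no edges, and its single vertex has label $1$.

For this graph, the terms with a positive power of $\overline\psi$ have codimension greater than $g-1$. The fibers of $\varpi$ over a point of $\fM_n$ are the stacks $\mathfrak P_{\beta,s'}$. By the discussion after Lemma \ref{lem:vertex}, the codimension $g-1$ part is
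\[
\sum_nJ_{g,n}(\overline Re,\dots,\overline Re)\,f^*\cZ_n .
\]
Now apply Lemma \ref{lem:idempotent} and Proposition \ref{prop:seidel}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:algebraic}}

By Lemma \ref{lem:nef} and Proposition \ref{prop:seidel}, $\alpha$ has positive valuation, and its leading coefficient is a nonzero multiple of a positive power of $u$. An element algebraic over $\C((w))$ is a Puiseux series with complex coefficients. So $\alpha$ is transcendental over $\C((w))$. By Weierstrass preparation, the substitution
\begin{equation}\label{substitution}
\C[[w]][[q^{n_0}]]\to\K,\qquad q^{n_0}\mapsto\alpha
\end{equation}
is therefore injective. Write $F(\alpha)$ for the image of $F\in\mathcal A$.

Expand $e$ in a basis of $H$. Its coordinates are algebraic over $\K_0$. By Lemma \ref{lem:polynomial} and Proposition \ref{prop:key}, all the elements $\kappa F(\alpha)$ with $F\in\mathcal A$ lie in one finite-dimensional $\C((w))$-subspace of the algebraic closure of $\K_0$ in $\K$.

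By the injectivity of \eqref{substitution}, series that are linearly independent over $\C$ have values that are linearly independent over $\C((w))$. Hence $\mathcal A$ is finite-dimensional.

The ratios of the values $F(\alpha)$ generate a field of transcendence degree at most one over $\C((w))$. So any three values satisfy a nonzero homogeneous polynomial with coefficients in $\C[[w]]$. By the injectivity of \eqref{substitution}, the three series satisfy it as well. Taking the coefficient of a suitable power of $w$ gives a nontrivial equation over $\C$. \qed

\section{From algebraicity to modularity}\label{s:modular}

Until \S\ref{ss:main}, the space $V$ is split of signature $(r,r)$ with $r\in\{2,3\}$. Let $L_0$ be the $\oo$-span of a hyperbolic basis $x_1,\dots,x_r,x_1',\dots,x_r'$. Fix $M\ge5$, put $P=M^2$, and let $\Phi\subset S(V)$ be the space of functions on $M^{-1}L_0/ML_0$. Every element of $S(V)$ lies in such a space. Let
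\[
\cF\subset\C[[q^{1/P}]]
\]
be the span of the series $F_{\lambda,\varphi}$, for all $\varphi\in\Phi$ and all functionals $\lambda$ on $\CH^r(X)$.

\subsection{Algebraicity and Hecke operators}

\begin{lemma}\label{lem:algebraic}
The space $\cF$ is finite-dimensional. It contains a nonzero modular form $F_0$ of weight $2r$ on a congruence subgroup, and $F/F_0$ is algebraic over $\C(j)$ for every $F\in\cF$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:prym} and Theorem \ref{thm:algebraic}, $\cF$ is finite-dimensional and any three of its elements satisfy a nontrivial homogeneous equation. It suffices to find two nonproportional modular forms in $\cF$.

The boundary of the Baily--Borel compactification of $X_\Delta$ has dimension $(r-1)^2<r^2-r$. So $r^2-r$ general hyperplanes cut out a complete $r$-dimensional subvariety of $X_\Delta$. It has positive intersection number with every nonzero effective cycle of codimension $r$. Apply Theorem \ref{thm:KM} to this subvariety and to the cosets of $x_1+x_1'$ and $x_1+2x_1'$ modulo $ML_0$. We obtain two nonzero modular forms, with exponents congruent to $2$ and to $4$ modulo $M$.
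\end{proof}

For a prime $\ell\nmid6M$ and $F=\sum_{n\in P^{-1}\Z}a(n)q^n$, put
\[
\mathsf U_\ell F=\sum_{n\in P^{-1}\Z}a(\ell n)q^n,\qquad \mathsf V_\ell F=\sum_na(n)q^{\ell n}.
\]
For $\varphi\in\Phi$, define $\varphi_\ell\in\Phi$ by $\varphi_\ell(x)=\varphi(\ell x)$ for $x\in M^{-1}L_0$. The next lemma is a form of the Eichler commutation relation.

\begin{lemma}\label{lem:hecke}
For all $\lambda$ and all $\varphi\in\Phi$ we have
\[
\mathsf U_\ell F_{\lambda,\varphi}+\ell^{2r-1}\,\mathsf V_\ell F_{\lambda,\varphi_\ell}\in\cF .
\]
\end{lemma}

\begin{proof}
Consider the lattices $\ell L_0\subset L'\subset L_0$ for which $L'/\ell L_0$ is totally isotropic and free of rank $r$ over $\oo/\ell$. By strong approximation they form one orbit under $\SU(L_0)$. Hence each is $\sigma L_0$ for a similitude $\sigma$ with multiplier $\ell$. The function $(\varphi\,1_{M^{-1}L'})\circ\sigma$ lies in $\Phi$, so \eqref{similitude} gives
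\begin{equation}\label{neighbor}
\sum_n\lambda\big(Z(\ell n,\varphi\,1_{M^{-1}L'})\big)\,q^n\in\cF .
\end{equation}

We sum over $L'$. For this we count the $L'$ whose image in $L_0/\ell L_0$ contains a given isotropic vector $x$.

If $\ell$ is inert, the count is $c=\prod_{i=1}^{r-1}(\ell^{2i-1}+1)$ for $x\ne0$, and $c(1+\ell^{2r-1})$ for $x=0$.

If $\ell=\varpi\overline\varpi$ is split, then $x$ has two components. According as none, one, or both of them vanish, the count is the Gaussian binomial coefficient
\[
c=\binom{2r-2}{r-1}_{\!\ell},\qquad c'=\binom{2r-1}{r-1}_{\!\ell},\qquad c''=\binom{2r}{r}_{\!\ell}.
\]
We have $c''=(\ell^r+1)c'$ and $(\ell^r-1)c'=(\ell^{2r-1}-1)c$. So $c''-2c'+c=\ell^{2r-1}c$, and the count equals
\[
c+c\,\ell^{2r-1}1_{\ell L_0}(x)+(c'-c)\big(1_{\varpi L_0}(x)+1_{\overline\varpi L_0}(x)\big).
\]

In both cases the first two terms contribute $c$ times the series in the lemma to the sum of \eqref{neighbor}. The remaining terms in the split case contribute elements of $\cF$, by \eqref{similitude} for the scalars $\varpi$ and $\overline\varpi$.
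\end{proof}

\subsection{Holomorphy}

Write $q=e^{2\pi i\tau}$, with $\tau$ in the upper half-plane $\mathcal H$.

\begin{proposition}\label{prop:holomorphic}
There is a normal subgroup $\Pi\subset\SL_2(\Z)$ of finite index such that $\cF$ consists of holomorphic modular forms of weight $2r$ on $\Pi$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:algebraic}, each $F\in\cF$ converges for large $\mathrm{Im}(\tau)$. It continues analytically along every path in $\mathcal H$ that avoids a certain discrete set. Let $y_0\ge0$ be minimal such that all elements of $\cF$ converge for $\mathrm{Im}(\tau)>y_0$.

Suppose $y_0>0$. Then some $F=F_{\lambda,\varphi}$ has a singular point $\tau_0$ on the line $\mathrm{Im}(\tau)=y_0$, and it has only finitely many singular points on this line modulo $P$. For large $\ell$, the point $\tau_0+iP/\ell$ with $i\in\Z$ is singular only if $\ell\mid i$. Hence
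\[
\mathsf U_\ell F(\tau)=\frac1\ell\sum_{i\bmod\ell}F\Big(\frac{\tau+iP}{\ell}\Big)
\]
is singular at $\ell\tau_0$. But Lemma \ref{lem:hecke} shows that it is holomorphic for $\mathrm{Im}(\tau)>y_0$. Thus $y_0=0$.

Now $F/F_0$ is meromorphic on $\mathcal H$ and algebraic over $\C(j)$. So it has finitely many translates under $\SL_2(\Z)$, and these are meromorphic at $\infty$. As $\cF$ is finite-dimensional, there is a subgroup $\Pi$ as in the statement for which every $F\in\cF$ is a modular form, possibly with poles at the cusps.

Define the order of the pole of $F$ at the cusp $\gamma\infty$, for $\gamma\in\SL_2(\Z)$, to be minus the leading exponent of $F|\gamma$. Suppose the largest order $\nu$ occurring in $\cF$ is positive. It is attained by some $F=F_{\lambda,\varphi}$ at a cusp $a/c$, with $a$ and $c$ coprime and $c\ne0$. Take $\ell\nmid6Mc$.

Let $\sigma$ be an integral matrix of determinant $\ell$ that sends the primitive vector $(\ell a,c)$ to $t$ times a primitive vector. The order of $F|\sigma$ at $\ell a/c$ is $t^2/\ell$ times the order of $F$ at the image cusp. Among the $\ell+1$ matrices occurring in Lemma \ref{lem:hecke}, the matrix $\mathrm{diag}(1,\ell)$ has $t=\ell$ and image cusp $a/c$. All the others have $t=1$. So the lemma gives an element of $\cF$ with a pole of order $\ell\nu$, a contradiction.
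\end{proof}

\subsection{Congruence subgroups}

Let $\mathcal M$ be the space of all holomorphic modular forms of weight $2r$ on finite index subgroups of $\SL_2(\Z)$. The group $\GL_2(\Q)^+$ acts on it. For $F\in\mathcal M$, the average of $F$ over a sufficiently small congruence subgroup is independent of that subgroup. This defines a projection $\pr$ from $\mathcal M$ onto the forms on congruence subgroups. It commutes with $\GL_2(\Q)^+$, because conjugation preserves the congruence topology.

The following lemma is due to Serre and Berger \cite{Ber}; see also \cite[\S4]{CDT}. We include the proof.

\begin{lemma}\label{lem:berger}
Let $\ell\ge5$ be a prime not dividing the index of $\Pi$. Suppose $F\in\mathcal M$ is $\Pi$-invariant and $\pr(F)=0$. For every integral matrix $\sigma$ of determinant $\ell$, the average of $F|\sigma$ over $\Pi$ is zero.
\end{lemma}

\begin{proof}
As $\Pi$ is normal, we may assume $\sigma=\mathrm{diag}(\ell,1)$. Put $G_1=\SL_2(\Z)$, $G_2=\sigma^{-1}G_1\sigma$, and $G_0=G_1\cap G_2$. Write $\Pi_1=\Pi$ and $\Pi_2=\sigma^{-1}\Pi\sigma$.

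The group $\Pi$ surjects onto $\SL_2(\F_\ell)$, so $G_0$ surjects onto each $G_i/\Pi_i$. Let $\Pi_0=(\Pi_1\cap G_0)(\Pi_2\cap G_0)$. The map $G_0\to G_0/\Pi_0$ extends to both $G_1$ and $G_2$. It therefore extends to their amalgam over $G_0$, which is $\SL_2(\Z[1/\ell])$ by Ihara's theorem \cite[II.1.4]{Trees}. Every finite index subgroup of $\SL_2(\Z[1/\ell])$ is a congruence subgroup \cite{Ser}, so $\Pi_0$ is a congruence subgroup.

The average of $F|\sigma$ over $\Pi_1\cap G_0$ is $\Pi_0$-invariant. It is thus equal to its image under $\pr$, which is zero.
\end{proof}

\begin{proposition}\label{prop:congruence}
Every element of $\cF$ is modular for a congruence subgroup.
\end{proposition}

\begin{proof}
Fix $\lambda$, and write
\[
F_{\lambda,\varphi}-\pr(F_{\lambda,\varphi})=\sum_{n\in P^{-1}\Z}a_\varphi(n)q^n .
\]
Apply $1-\pr$ to the series in Lemma \ref{lem:hecke}. The result is $\Pi$-invariant, and its average over $\Pi$ vanishes by Lemma \ref{lem:berger}. So there is a finite set of primes $\Sigma$, containing the divisors of $6M$, such that
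\begin{equation}\label{recursion}
a_\varphi(\ell n)=-\ell^{2r-1}a_{\varphi_\ell}(n/\ell)
\end{equation}
for all $\ell\notin\Sigma$ and $n\in P^{-1}\Z$. The right side is zero if $n/\ell\notin P^{-1}\Z$.

Fix $\varphi$ and a positive $\Sigma$-unit $n_1\in P^{-1}\Z$. Let
\[
F=\sum_ta_\varphi(n_1t)\,q^{n_1t},
\]
where $t$ runs over the positive integers prime to $\Sigma$. This is a linear combination of rational translates of an element of $\mathcal M$, so it lies in $\mathcal M$. By \eqref{recursion} its coefficients vanish unless $t=i^2$ is a square, and they are then $O(i^{2r-1})$. Therefore
\[
y^{2r}\int_0^P|F(x+\sqrt{-1}\,y)|^2\,dx=O(y^{1/2})\qquad\text{as }y\to0 .
\]
Long closed horocycles equidistribute on a finite area quotient of $\mathcal H$ \cite{Sar}, and $y^{2r}|F|^2$ is a continuous nonnegative function on such a quotient. Hence $F=0$.

Varying $n_1$ shows that $F_{\lambda,\varphi}-\pr(F_{\lambda,\varphi})$ is constant. It has positive weight, so it is zero.
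\end{proof}

\subsection{The main result}\label{ss:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For split $V$ of signature $(2,2)$ or $(3,3)$, part (1) follows from Lemma \ref{lem:algebraic}. Part (2) follows from Propositions \ref{prop:holomorphic} and \ref{prop:congruence}.

In the other cases we choose $V'$ so that $V\oplus V'$ is split of signature $(3,3)$. This is possible because hermitian spaces over $\kk$ are classified by signature and discriminant. If $V$ has signature $(2,3)$, then $V'$ is a positive line and $X'$ is a point. If $V$ is nonsplit of signature $(2,2)$, then $V'$ is anisotropic of signature $(1,1)$, and $X'$ is a tower of complete curves.

For $\varphi'\in S(V')$ put
\[
\vartheta_{\varphi'}=\sum_n\deg Z(n,\varphi')\,q^n,
\]
with the degree normalized compatibly in the tower. This is a binary theta series in the first case, and the integral of the Kudla--Millson theta kernel \cite{KM} in the second. In both cases it is a holomorphic modular form of weight $\dim V'$ on a congruence subgroup, and the span of the $\vartheta_{\varphi'}$ is stable under $\SL_2(\Q)$. The constant term is a nonzero multiple of $\varphi'(0)$. It follows that these forms have no common zero in $\mathcal H$ or at a cusp.

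Given $\lambda$, restrict classes from the Shimura variety of $V\oplus V'$ to $X\times X'$, push them forward to $X$, and apply $\lambda$. By \eqref{product}, the series attached to this functional and to $\varphi\otimes\varphi'$ is
\[
F_{\lambda,\varphi}\cdot\vartheta_{\varphi'} .
\]
By the split case, this product is a holomorphic modular form of weight $6$ on a congruence subgroup. For fixed $\varphi$ and $\varphi'$ it stays in a finite-dimensional space as $\lambda$ varies.

Choosing $\varphi'$ with $\vartheta_{\varphi'}\ne0$ proves (1). It also shows that $F_{\lambda,\varphi}$ is the expansion of a meromorphic modular form of weight $\dim V$ on a congruence subgroup. Its poles lie among the zeros of every $\vartheta_{\varphi'}$, so there are none. This proves (2).
\end{proof}

\end{document}
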